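\documentclass[11pt,a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{{\mathbb C}}\newcommand{\BE}{{\mathbb E}}
\newcommand{\BF}{{\mathbb F}}\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\ord}{{\mathrm{ord}}}\newcommand{\Res}{{\mathrm{Res}}}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}
\newcommand{\bt}{{\mathbf t}}\newcommand{\bc}{{\mathbf c}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Random reciprocal polynomials]{Power sums of $2$-adic roots and the irreducibility of random reciprocal Littlewood polynomials}
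\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a reciprocal polynomial of degree $n$ with random coefficients $\pm1$ is irreducible over $\BQ$ with probability $1-O(n^{-1/2})$, apart from the forced factor $x+1$ when $n$ is odd. The result is unconditional, it holds in all degrees, and the exponent is best possible. It extends to a large class of bounded distributions, including the uniform distribution on any four or more consecutive integers. The proof compares the complex and the $2$-adic power sums of the roots of a hypothetical factor, and rests on the exact $2$-divisibility of certain alternating sums over a cube.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $n\geq 4$ be an integer, and put $m=\lfloor n/2\rfloor$. We consider the monic reciprocal polynomial
\[P(x)=\sum_{i=0}^n a_ix^i,\qquad a_0=1,\quad a_i=a_{n-i},\]
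whose free coefficients $a_1,\ldots,a_m$ are independent random integers. If $n$ is odd, then $x+1$ always divides $P$, and we put $P^\flat=P/(x+1)$. If $n$ is even, we put $P^\flat=P$. The problem is to decide whether $P^\flat$ is irreducible over $\BQ$ with probability tending to $1$ as $n\to\infty$. The basic case is that of \emph{Littlewood polynomials}, all of whose coefficients are $\pm1$. We fix $B\geq1$ and $0<\delta\leq 1/2$, and we always suppose that $|a_i|\leq B$ for all $i$. Our only other hypothesis is
\[\BP(a_i\equiv t \bmod 4)\leq(1-\delta)\,\BP(a_i\equiv t\bmod 2)\quad\text{for $1\leq i<m$ and $t\in\BZ$.}\leqno{(\mathbf{Bal})}\]
Thus the parity of $a_i$ may be constant, but it must not determine $a_i$ modulo $4$. The $a_i$ need not be identically distributed.

\begin{thm}\label{main1}
Under Condition $(\mathrm{Bal})$, the polynomial $P^\flat$ is irreducible over $\BQ$ with probability $1-O(n^{-1/2})$. The implied constant depends only on $B$ and $\delta$.
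\end{thm}

Condition $(\mathrm{Bal})$ holds with $\delta=1/2$ for uniform signs, and with $\delta=1/3$ for the uniform distribution on at least four consecutive integers. This gives the following corollary.

\begin{coro}\label{cor1}
Let $S$ be either $\{-1,1\}$ or a fixed set of at least four consecutive integers. Among the monic reciprocal polynomials $P$ of degree $n$ with $a_1,\ldots,a_m\in S$, the proportion for which $P^\flat$ is reducible is $O_S(n^{-1/2})$.
\end{coro}

\noindent The closest earlier result known to us is that of Hokken and Koukoulopoulos \cite{HK}. For even $n$, they prove irreducibility with probability $1-O(n^{-c})$, for some $c>0$, under a Fourier-theoretic condition on the distribution, and they also study the Galois group. Their condition holds for the uniform distribution on at least $35$ consecutive integers. As far as we know, the case of reciprocal Littlewood polynomials was open. Corollary \ref{cor1} settles it, and lowers $35$ to $4$. Condition $(\mathrm{Bal})$ fails for two or three consecutive integers, and we prove nothing in those cases.

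When no symmetry is imposed, the problem goes back to Odlyzko and Poonen \cite{OP}. Konyagin \cite{Kon} excluded factors of degree up to $cn/\log n$ for coefficients $0$ and $1$. Breuillard and Varj\'u \cite{BV} proved irreducibility for general distributions under the Riemann hypothesis for Dedekind zeta functions. Bary-Soroker and Kozma \cite{BK}, and then Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}, obtained unconditional results by comparing the factorizations modulo four primes, and \cite{HK} builds on this method. The factorization over $\BZ_2$ was used by Bary-Soroker, Hokken, Kozma and Poonen \cite{BHKP} to treat Littlewood polynomials of certain special degrees. Note that the classical device of replacing one factor by its reversal (see \cite{Fil}) gives no information when the factors are reciprocal.

\medskip

The main obstruction to irreducibility comes from cyclotomic factors of small degree, in the following sense (see Theorem \ref{main2'}).

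\begin{thm}\label{main2}
Assume Condition $(\mathrm{Bal})$, and let $\omega\geq1$ be an integer. With probability $1-O(n^{-\omega})$, the polynomial $P$ is the product of one irreducible polynomial and of cyclotomic polynomials of total degree $O(1)$. The implied constants depend only on $B$, $\delta$ and $\omega$.
\end{thm}

As an application, we show that the exponent in Theorem \ref{main1} cannot be improved.

\begin{thm}\label{main3}
Let $n$ be even. The proportion of reciprocal Littlewood polynomials of degree $n$ which are reducible is
\[\sqrt{\frac{8}{\pi n}}+O\Big(\frac1n\Big)\ \text{ if $n\equiv2\bmod 6$},\qquad\text{and}\qquad O\Big(\frac1n\Big)\ \text{ otherwise}.\]
\end{thm}

\noindent Here is the plan of the proof of these theorems. Once the parities of the $a_i$ are fixed, a rational factor of $P$ is essentially the Hensel lift of one of $\exp(O(n/\log n))$ fixed factors modulo $2$. We examine the first $K$ power sums of its roots, where $K$ has order at most $n/\log n$. Viewed over $\BC$, they take at most $C^K$ values once the outer coefficients of $P$ are known. Viewed over $\BQ_2$, they depend so strongly on the middle coefficients that, for any fixed $J$, no value has probability much larger than $2^{-JK}$. Taking $J$ large excludes the factor. Testing $p$-adic factors by their power sums is the principle of van Hoeij's factoring algorithm \cite{vH}, and counting polynomials by their power sums is the method of Dubickas and Konyagin \cite{DK}.

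\bigskip

\section{The arithmetic of the trace polynomial}
From now on we assume Condition $(\mathrm{Bal})$, and we condition on $a_m$ and on the parities of all the $a_i$. Thus we may suppose that $a_m$ is constant, and that each $a_i$ with $1\leq i<m$ has constant parity and lies in each of two classes modulo $4$ with probability at least $\delta$. We fix an integer $\omega\geq1$, take $n$ large, and put $L=\log n$. Implied constants, and the constants denoted by $C$, may depend on $B$, $\delta$ and $\omega$.

We shall use the following observation of Odlyzko \cite{Odl}. If a random vector $\xi$ over $\BF_2$ has independent coordinates, each taking both values with probability at least $\delta$, and $W$ is an affine subspace of codimension $r$, then
\begin{equation}\label{odl}
\BP(\xi\in W)\leq(1-\delta)^r.
\end{equation}
Indeed, on $W$ some $r$ of the coordinates are determined by the others.

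\subsection{The trace polynomial and the head}
Put $y=x+x^{-1}$. For monic $A\in\BZ[y]$ of degree $k$, we write $A^\sharp(x)=x^kA(x+x^{-1})$. For $t\in\BZ$, let $Y_t\in\BZ[y]$ be the polynomial equal to $x^t+x^{-t}$, so that
\begin{equation}\label{cheb}
Y_{-t}=Y_t,\qquad Y_1=y,\qquad Y_sY_t=Y_{s+t}+Y_{s-t}.
\end{equation}
Put $u_0=1$. For $i\geq1$, put $u_i=Y_i$ if $n$ is even, and $u_i=Y_i-u_{i-1}$ if $n$ is odd. Then $u_i$ is monic of degree $i$, we have $u_{i+1}=yu_i-u_{i-1}$ for $i\geq2$, and
\[P^\flat=T^\sharp,\qquad\text{where}\quad T=\sum_{i=0}^ma_{m-i}u_i.\]
We call $T$ the \emph{trace polynomial}. It is monic of degree $m$, and its reduction $D\in\BF_2[y]$ is not random. Put $h=\lfloor m/10\rfloor$, and call
\[H(x)=\sum_{i<h}a_ix^i\]
the \emph{head} of $P$. The coefficients of the $u_i$ in $T$ with $1\leq i\leq 9m/10$ are independent of $H$.

For a monic polynomial $A$ in $y$, let $p_l(A)$ be the sum of the $l$-th powers of its roots, and put
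\[\Phi_K(A)=\big(p_1(A),\ p_2(A)/2,\ \ldots,\ p_K(A)/K\big).\]
Clearly $\Phi_K(AA')=\Phi_K(A)+\Phi_K(A')$.

\subsection{Divisibility by a fixed polynomial}
The next estimate is of Hal\'asz type (compare \cite{Hal} and \cite{FJZ}).

\begin{prop}\label{fixed}
Let $A\in\BZ[y]$ be monic of degree $k$, with $1\leq k\leq m/10$. Conditionally on any value of $H$, the probability that $A$ divides $T$ is at most $(Ck/m)^{k/2}$.
\end{prop}
\begin{proof}
The polynomials $u_1$ and $u_2$ are coprime in $\BQ[y]$, and hence so are $u_s$ and $u_{s+1}$ for all $s\geq1$. For $s\geq k$, the span of $u_{s-k+1},\ldots,u_{s+k}$ contains $fu_s+gu_{s+1}$ whenever $\deg f,\deg g<k$. It therefore maps onto $\BQ[y]/(A)$. Hence there are $t\geq m/(3k)$ disjoint sets $I_1,\ldots,I_t\subset[1,9m/10]$, each of which indexes a basis of $\BQ[y]/(A)$.

Identify $\BZ[y]/(A)$ with $\BZ^k$. For $i$ in one of these sets, $a_{m-i}$ takes two distinct values with probability $\gg1$ each. If $d_i$ is their difference, then $|\BE e^{2\pi\sqrt{-1}\,\theta a_{m-i}}|\leq\exp(-\kappa\sin^2\pi d_i\theta)$ with $\kappa\gg1$. By Fourier inversion and H\"older's inequality, the probability in question is at most
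\[\prod_{s=1}^t\Big(\int_{(\BR/\BZ)^k}\prod_{i\in I_s}\exp\big(-\kappa t\sin^2\pi\langle\xi,d_iu_i\rangle\big)\,d\xi\Big)^{1/t}.\]
Each map $\xi\mapsto(\langle\xi,d_iu_i\rangle)_{i\in I_s}$ is a surjective endomorphism of the torus, and so preserves its measure. Thus each integral equals $(\int_0^1\exp(-\kappa t\sin^2\pi\theta)\,d\theta)^k\leq(C/t)^{k/2}$.
\end{proof}

\subsection{Factorization over $\BZ_2$}
\begin{lem}\label{divisors}
Let $d\geq2$ and $1\leq t\leq d$. A non-zero polynomial in $\BF_2[y]$ of degree at most $d$ has at most
\[(d+1)^{2\sqrt d}\,(ed/t)^{2t/\log_2d}\]
divisors of degree at most $t$. In particular, it has $2^{o(d)}$ divisors.
\end{lem}
\begin{proof}
There are at most $2\sqrt d$ irreducible polynomials of degree at most $\frac12\log_2d$, and each occurs with exponent at most $d$. There are at most $2d/\log_2d$ other irreducible factors, counted with multiplicity, and the divisor contains at most $2t/\log_2d$ of them. Now use $\sum_{i\leq s}\binom Ni\leq(eN/s)^s$.
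\end{proof}

If $D=D_1D_2$ with $D_1$ and $D_2$ coprime, then Hensel's lemma gives a unique factorization $T=T_1T_2$ into monic polynomials in $\BZ_2[y]$ which reduce to $D_1$ and $D_2$. Since $D$ may have repeated factors, not every divisor of $T$ has this form. However, it is nearly so.

\begin{prop}\label{hensel}
With probability $1-O(n^{-\omega})$, the following holds. For every monic divisor $A\in\BZ[y]$ of $T$, there are a coprime factorization $D=D_1D_2$ and monic $R_1,R_2\in\BZ_2[y]$ such that
\[AR_1=T_1R_2,\qquad\deg R_1+\deg R_2\leq2m/L^5.\]
\end{prop}
\begin{proof}
Write $D=\prod g^{e_g}$ with $g$ irreducible, and choose monic lifts $\wt g\in\BZ[y]$. Write $T=\prod\wt g^{\,e_g}+2S$, where $\deg S<m$. The coordinates of the reduction $\ov S$ on $u_1,\ldots,u_{m-1}$ satisfy the hypothesis of \eqref{odl}. So a given divisor of $D$ of degree $t$ divides $\ov S$ with probability at most $(1-\delta)^{t-1}$. For $t\geq m/L^5$ there are $e^{o(t)}$ such divisors, by Lemma \ref{divisors}. We may therefore assume that
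\[\deg\gcd(\ov S,D)\leq m/L^5.\]

Let $T_g$ be the Hensel lift of $g^{e_g}$, and put $e=e_g$ and $t=\ord_g(\ov S)$. Suppose first that $t<e/2$, and let $\theta\in\ov\BQ_2$ be a root of $\wt g$. The coefficient of $z^i$ in $T(\theta+z)$ has valuation at least $2$ for $i<t$, exactly $1$ for $i=t$, at least $1$ for $t<i<e$, and $0$ for $i=e$. As $e/(e-t)<2$, the segment from $(t,1)$ to $(e,0)$ is an edge of the Newton polygon. So $T_g$ has a root $\theta+z$ with $\ord_2z=1/(e-t)$. The field generated by this root contains $\theta$, by Hensel's lemma, and hence has ramification index at least $e-t$. Its minimal polynomial $E_g$ thus satisfies $\deg(T_g/E_g)\leq t\deg g$. If $t\geq e/2$, we put $E_g=1$. In both cases $\deg(T_g/E_g)\leq2\min(t,e)\deg g$, whence
\[\sum_g\deg(T_g/E_g)\leq2m/L^5.\]
Now write $A=\prod A_g$ with $A_g\mid T_g$. Let $D_1$ be the product of those $g^{e_g}$ for which $E_g\neq1$ and $E_g\mid A_g$. If $g\mid D_1$, then $T_g/A_g$ divides $T_g/E_g$; otherwise $A_g$ divides $T_g/E_g$. We take $R_1=\prod_{g\mid D_1}T_g/A_g$ and $R_2=\prod_{g\nmid D_1}A_g$.
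\end{proof}

\bigskip

\section{Power sums of $2$-adic roots}
In this section we fix a coprime factorization $D=D_1D_2$, and put $k_1=\deg D_1\geq1$. The main result (Theorem \ref{anti}) says that $\Phi_K(T_1)$ is very unlikely to take any prescribed value. The power sums of $T_1$ are complicated functions of the coefficients. However, their alternating sum over a cube of even dimension $j$ is divisible by a known power of $2$, and the quotient modulo $2$ is an explicit multilinear form. We show that this form is far from degenerate. Each even $j\geq4$ then supplies one random binary digit of each of the $K$ coordinates.

\subsection{Exact $2$-divisibility of alternating sums}
In this subsection, $T=T_1T_2$ is any monic polynomial in $\BZ_2[y]$ reducing to $D$. For a rational function of $y$, let $\Res_1$ denote the sum of its residues at the roots of $T_1$. If $g\in\BZ_2[y]$, then $\Res_1(g/T^l)$ is the coefficient of $y^{lk_1-1}$ in the remainder of $gT_2^{-l}$ modulo $T_1^l$. So it lies in $\BZ_2$, and its reduction is $\Lambda_l(\ov g)$, where
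\[\Lambda_l:\BF_2[y]/(D_1^l)\longrightarrow\BF_2\]
is a linear form which does not depend on $T$. From this description, $\Lambda_l$ vanishes on no non-zero ideal. We put
\[\nu(j)=j+\ord_2\big((j-1)!\big).\]

\begin{prop}\label{cube}
Let $f\in\BQ_2[y]$ have derivative $f'\in\BZ_2[y]$, and let $F(T)$ be the sum of $f$ over the roots of $T_1$. Let $j\geq2$ be even, and let $v_1,\ldots,v_j\in\BZ_2[y]$ have degree less than $m$. Then
\[\sum_{S\subset\{1,\ldots,j\}}(-1)^{|S|}F\Big(T+2\sum_{i\in S}v_i\Big)\equiv2^{\nu(j)}\Lambda_j\big(\ov{f'}\,\ov v_1\cdots\ov v_j\big)\mod 2^{\nu(j)+1}\BZ_2.\]
\end{prop}
\begin{proof}
Let $v\in\BZ_2[y]$ have degree less than $m$. By Hensel's lemma over $\BZ_2[[z]]$, we have $T+zv=T_{1,z}T_{2,z}$, with monic factors which specialize to $T_1$ and $T_2$ at $z=0$. In $\BQ_2(y)[[z]]$ we have
\[\log(1+zv/T)=\log(T_{1,z}/T_1)+\log(T_{2,z}/T_2).\]
The coefficients of the second term on the right are regular at the roots of $T_1$. Those of the first term have no other poles, and its expansion at $y=\infty$ is $-\sum_{l\geq1}(p_l(T_{1,z})-p_l(T_1))y^{-l}/l$. We multiply by $f'$, apply $\Res_1$, and put $z=2$. This gives
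\[F(T+2v)-F(T)=\sum_{l\geq1}\frac{(-2)^l}{l}\Res_1\frac{f'v^l}{T^l}.\]
By the multinomial theorem, the alternating sum in the proposition is therefore
\[\sum_{e_1,\ldots,e_j\geq1}\frac{(-2)^l(l-1)!}{e_1!\cdots e_j!}\Res_1\frac{f'v_1^{e_1}\cdots v_j^{e_j}}{T^l},\qquad l=e_1+\cdots+e_j.\]
Since $\ord_2(e!)\leq e-1$, the numerical factor has valuation at least $j+\ord_2((l-1)!)$. For $l>j$ this exceeds $\nu(j)$, because $j$ is even. There is only one term with $l=j$, and its numerical factor has valuation exactly $\nu(j)$.
\end{proof}

\subsection{Non-degeneracy of the multilinear form}
For a set $I$ of indices, let $V(I)\subset\BF_2[y]$ be the span of the $\ov u_i$ with $i\in I$. In the language of \cite{GW}, the next proposition gives a lower bound for an analytic rank.

\begin{prop}\label{rank}
For each $j\geq3$ there is $\kappa>0$ with the following property. Suppose that $k_1\leq11m/20$ and that $k_1$ is large in terms of $j$. Let $q\in\BF_2[y]$ be non-zero of degree less than $k_1$. Then there are disjoint intervals $I_1,\ldots,I_j\subset[1,9m/10]$, each containing at most $k_1$ integers, such that for independent uniform $v_i\in V(I_i)$ we have
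\begin{equation}\label{bias}
\BP\big(\Lambda_j(qv_1\cdots v_{j-1}v)=0\text{ for all }v\in V(I_j)\big)\leq2^{-\kappa k_1}.
\end{equation}
\end{prop}
\begin{proof}
We work in $\BF_2[y]$, and put $\Lambda(g)=\Lambda_j(qg)$. For $\bt=(t_1,\ldots,t_j)\in\BZ^j$, put $Y_\bt=Y_{t_1}\cdots Y_{t_j}$. By \eqref{cheb} we have $yY_{s+t}=Y_{s+1}Y_t+Y_sY_{t-1}$. Induction on $j$ then gives
\begin{equation}\label{merge}
y^{j-1}Y_{t_1+\cdots+t_j}\in\mathrm{span}\{Y_{\bt'}:\|\bt'-\bt\|_\infty<j\}.
\end{equation}

Since $j\geq3$, every $\tau\in[0,j]$ is a sum $\tau_1+\cdots+\tau_j$ in which the $|\tau_i|$ are distinct and lie in $(0,3/2)$: take a general point of the hyperplane near $(\tau/j,\ldots,\tau/j)$. By compactness, there is $\varepsilon=\varepsilon(j)>0$ such that the numbers $0,|\tau_1|,\ldots,|\tau_j|,3/2$ can always be taken to be more than $10\varepsilon$ apart. Put $w=\lfloor\varepsilon k_1\rfloor$. Call $\bt$ \emph{spaced} if the intervals
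\[I_i=\big[\,|t_i|-2w-1,\ |t_i|+2w\,\big]\]
are disjoint and contained in $[1,3k_1/2]$, and hence in $[1,9m/10]$. For each multiple $t$ of $w$ in $[0,jk_1]$, we can choose a vector with coordinate sum $t$ such that all vectors within distance $j$ of it are spaced. Let $\mathcal T$ be the set of all these neighbouring vectors. Its size $b$ is bounded in terms of $j$. For $\bt\in\mathcal T$, put
\[U_\bt=\{g\in\BF_2[y]:\Lambda(Y_\bt gf)=0\text{ whenever }\deg f\leq2w\}.\]

We claim that some $U_\bt$ contains no non-zero polynomial of degree at most $w/b$. If not, choose one such polynomial from each $U_\bt$, and let $Q$ be their product. Then $\deg Q\leq w$, and $\Lambda(QY_\bt f)=0$ for all $\bt\in\mathcal T$ and $\deg f\leq w$. By \eqref{merge},
\[\Lambda(Qy^{j-1}Y_tf)=\Lambda(Qy^{j-1}Y_{t+1}f)=0\qquad(\deg f\leq w)\]
for each multiple $t$ of $w$ in $[0,jk_1]$. The recurrence $Y_{s+1}=yY_s+Y_{s-1}$ now gives $\Lambda(Qy^{j-1}Y_s)=0$ for $1\leq s\leq jk_1$. Modulo $2$, these $Y_s$ span the multiples of $y$ of degree at most $jk_1$. So $\Lambda_j$ vanishes on the ideal generated by $qQy^j$, that is, $D_1^j$ divides $qQy^j$. This is impossible, since $k_1+w+j<jk_1$, and the claim follows.

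Take the intervals $I_i$ attached to such a $\bt$. In either parity of $n$, the space $V(I_i)$ contains $Y_s$ for $|s-|t_i||\leq2w$, and hence contains $\{Y_{t_i}f:\deg f\leq2w\}$. The left side of \eqref{bias} equals $\BE(-1)^{\Lambda(v_1\cdots v_j)}$, which is symmetric in the $j$ spaces. It does not decrease when the last space is replaced by a subspace, and so the same is true for each of the spaces (compare \cite{Lov}). Thus it is at most $\BP(f_1\cdots f_{j-1}\in U_\bt)$, where the $f_i$ are uniform of degree at most $2w$. By the claim, $U_\bt$ has at most $2^{2(j-1)w+1-w/b}$ elements of degree at most $2(j-1)w$. By Lemma \ref{divisors}, each non-zero one is a product $f_1\cdots f_{j-1}$ in $2^{o(w)}$ ways. The probability is therefore at most $j2^{-2w}+2^{-w/b+o(w)}$.
\end{proof}

\subsection{Anti-concentration}
\begin{thm}\label{anti}
For each integer $J\geq1$ there are an integer $N$ and $\kappa>0$, depending only on $J$ and $\delta$, with the following property. Suppose that $1\leq K\leq k_1\leq11m/20$, and that $k_1$ is large in terms of $J$ and $\delta$. Then, for every $\phi\in\BQ_2^K$ and every value of $H$,
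\[\BP\big(\Phi_K(T_1)\in\phi+2^N\BZ_2^K\ \big|\ H\big)\leq2^{-JK}+2^{-\kappa k_1}.\]
\end{thm}
\begin{proof}
All probabilities are conditional on $H$. Let $\psi$ be a character of $\BQ_2$ with kernel $\BZ_2$. We first show that, for even $j\geq4$ and $\bc\in\BZ^K\setminus2\BZ^K$,
\begin{equation}\label{fourier}
\big|\BE\,\psi\big(2^{-\nu(j)-1}\bc\cdot\Phi_K(T_1)\big)\big|\leq2^{-\kappa_jk_1},
\end{equation}
where $\kappa_j>0$ depends only on $j$ and $\delta$.

We have $\bc\cdot\Phi_K(T_1)=F(T)$ for $f=\sum c_ly^l/l$. The reduction $q$ of $f'$ is non-zero of degree less than $K$. Let $I_1,\ldots,I_j$ be given by Proposition \ref{rank}, and fix the coefficients of all $u_l$ with $l$ outside these intervals. Let $a'_{m-l}$ be independent copies of the remaining coefficients, and put
\[v_i=\sum_{l\in I_i}\tfrac12(a'_{m-l}-a_{m-l})u_l.\]
Apply the Cauchy--Schwarz inequality once for each of the $j$ blocks. This bounds the $2^j$-th power of the modulus of the mean of $\psi(2^{-\nu(j)-1}F(T))$ by the mean of the same character at the alternating sum of Proposition \ref{cube}. By that proposition, the bound is
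\begin{equation}\label{box}
\BE(-1)^{\Lambda_j(q\ov v_1\cdots\ov v_j)}.
\end{equation}
The coordinates of the $\ov v_i$ are independent, and each equals $1$ with probability between $\delta$ and $1/2$. Consider the vector
\[\ell=\big(\Lambda_j(q\ov v_1\cdots\ov v_{j-1}\ov u_l)\big)_{l\in I_j},\]
and let $|\ell|$ be its Hamming weight. Averaging over $v_j$ shows that \eqref{box} is at most $\BE(1-\delta)^{|\ell|}$.

Fix a vector $\ell_0$. If the $\ov v_i$ were uniform, linearity in $\ov v_1$ and \eqref{bias} would give $\BP(\ell=\ell_0)\leq\BP(\ell=0)\leq2^{-\kappa k_1}$. Put $\gamma=-\log_2(1-\delta)\in(0,1]$. When all the blocks but one are fixed, the condition $\ell=\ell_0$ is empty or defines an affine subspace. By \eqref{odl}, its probability is at most the $\gamma$-th power of its uniform measure. We replace the blocks by uniform ones, one at a time, using Jensen's inequality at each step. This gives
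\[\BP(\ell=\ell_0)\leq2^{-\gamma^{j-1}\kappa k_1}.\]
For $0<\theta<1$, at most $(e/\theta)^{\theta k_1}$ vectors have weight at most $\theta k_1$. So \eqref{box} is at most
\[(e/\theta)^{\theta k_1}2^{-\gamma^{j-1}\kappa k_1}+(1-\delta)^{\theta k_1},\]
and \eqref{fourier} follows on taking $\theta$ small.

Now put $N=\nu(2J+2)+1$, and let $\mathcal C$ be the set of all sums
\[\sum_{j=4,6,\ldots,2J+2}2^{-\nu(j)-1}\bc_j,\qquad\bc_j\in\{0,1\}^K.\]
Since $\nu$ is strictly increasing, the difference of two sums with different data has the form $2^{-\nu(j)-1}\bc$ with $\bc\in\BZ^K\setminus2\BZ^K$, where $j$ is the largest index at which the data differ. In particular $|\mathcal C|=2^{JK}$. The indicator function of the event in the theorem is at most
\[\Big|\frac1{|\mathcal C|}\sum_{\xi\in\mathcal C}\psi\big(\xi\cdot(\Phi_K(T_1)-\phi)\big)\Big|^2.\]
We expand the square and take the mean. The diagonal terms contribute $2^{-JK}$, and \eqref{fourier} applies to all the others.
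\end{proof}

\bigskip

\section{Power sums of complex roots}
We now count the values of $\Phi_K(A)$ which are possible for rational factors $A$ of $T$ when the head is given. The roots near the unit circle contribute little to $\Phi_K(A)$. The other roots contribute a great deal, but they are almost determined by the head.

Let $c>0$ be a small constant, depending on $B$, $\delta$ and $\omega$, and put $K_0=\lfloor cn/L\rfloor$. The implied constants in this section do not depend on $c$. A \emph{scale} is a power of two $M$ with $2\leq M\leq2K_0$. Put $r_M=1-3/(2M)$, and note that $1/16\leq r_M^M\leq e^{-1}$. Let $\mathcal Z_M$ be the set of the $32M$ points $r_M\zeta$ with $\zeta^{32M}=1$. Every $\alpha$ with $1/M\leq1-|\alpha|\leq2/M$ lies within $0.6/M$ of $\mathcal Z_M$.

\subsection{Good heads}
\begin{defn}\label{good}
Given constants $C_0$ and $C_1$, the head $H$ is \textbf{good} if
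\begin{itemize}
\item[(i)] $|H(z)|\geq n^{-C_0}$ for every scale $M$ and every $z\in\mathcal Z_M$;
\item[(ii)] $\sum_{z\in\mathcal Z_M}\log^+\big(\sqrt M/|H(z)|\big)\leq C_1M$ for every scale $M\geq L^{12}$.
\end{itemize}
\end{defn}

\begin{prop}\label{goodprob}
There are $C_0$ and $C_1$ such that, for all sufficiently small $c$, the head is good with probability $1-O(n^{-\omega})$.
\end{prop}
\begin{proof}
Let $z\in\mathcal Z_M$, and put $b=\lceil\log8B\rceil$, so that $16^{-b}\leq|z|^{bM}\leq1/(8B)$. Choose $t\ll L$ with $(1-\delta)^t\leq n^{-\omega-1}$. If $c$ is small, then $tbM<h$. Fix all the coefficients except $a_{bM},a_{2bM},\ldots,a_{tbM}$. Two different choices of these give values of $H(z)$ at distance at least $\frac1216^{-bt}$. Hence $|H(z)|<\frac1416^{-bt}$ has probability at most $(1-\delta)^t$. There are fewer than $n$ points $z$ in all, and this proves (i).

For (ii), let $M\geq L^{12}$ and $\eta=L^{-2}$, and put
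\[\varphi(u)=(|u|^2+\eta^2)^{-1/4},\qquad\Xi=\sum_{z\in\mathcal Z_M}\varphi\big(H(z)/\sqrt M\big).\]
We have $\log^+(1/|u|)\ll\varphi(u)$ for $|u|\geq\eta$, and $\varphi(u)\gg L$ for $|u|\leq\eta$. So when (i) holds, the sum in (ii) is $O(\Xi)$. Since $|z^i|\geq1/16$ for $i\leq M$, the Kolmogorov--Rogozin inequality \cite{Rog}, applied to the real or to the imaginary part, gives
\[\BP\big(|H(z)|\leq s\sqrt M\big)\ll s+M^{-1/2}\qquad(s>0).\]
It follows that $\BE\,\Xi\ll M(1+M^{-1/2}\eta^{-1/2})\ll M$.

The first and second derivatives of $\varphi$ are $O(\eta^{-3/2})$ and $O(\eta^{-5/2})$. By Taylor's formula, a change of $a_i$ alone changes $\Xi$ by at most
\[\sigma_i=C\Big(M^{-1/2}\Big|\sum_{z\in\mathcal Z_M}\gamma_zz^i\Big|+\eta^{-5/2}r_M^{2i}\Big),\]
where the numbers $\gamma_z=O(\eta^{-3/2})$ depend on $H$ but not on $i$. Parseval's identity on each run of $32M$ consecutive values of $i$ gives $\sum_i\sigma_i^2\leq v$, where $v\ll M\eta^{-5}=ML^{10}$ does not depend on $H$. In this situation, \cite[Theorem 6.7]{BLM} states that $\BP(\Xi>\BE\,\Xi+s)\leq e^{-s^2/(2v)}$. With $s=M$ the right side is at most $\exp(-L^2/C)$. Summing over the scales completes the proof.
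\end{proof}

\subsection{Zeros inside the unit disc}
We fix $C_0$ and $C_1$ as in Proposition \ref{goodprob}. A \emph{continuation} of $H$ is a polynomial $G\in\BZ[x]$ of degree at most $n$, with coefficients bounded by $B$, such that $G\equiv H\bmod x^h$. Both $H$ and $P$ are continuations. For $z\in\mathcal Z_M$, let $\Delta_z$ be the open disc of radius $0.8/M$ about $z$. Let $\Omega_K$ be the union of these discs over the scales $M\leq2K$.

\begin{prop}\label{zeros}
Let $c$ be sufficiently small. Let $H$ be good, let $G$ be a continuation of $H$, and let $2\leq K\leq K_0$.
\begin{itemize}
\item[(i)] We have $|G(z)|\geq|H(z)|/2$ for every scale $M$ and every $z\in\mathcal Z_M$.
\item[(ii)] The polynomial $G$ has $O(L)$ zeros in each $\Delta_z$, and $O(K+L^{13})$ zeros in $\Omega_K$.
\item[(iii)] Every zero $\alpha$ of $G$ with $|\alpha|\leq1-1/K$ lies in $\Omega_K$, and $H$ has a zero $\beta\in\Omega_K$ such that $|\alpha^{-l}-\beta^{-l}|\leq1$ for $1\leq l\leq K$.
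\end{itemize}
\end{prop}
\begin{proof}
For $|x|\leq1$ we have $|G(x)-H(x)|\leq Bn|x|^h$. Since $h/K_0\gg L/c$, this gives (i) for small $c$.

Let $S_z$ be the maximum of $|G|$ on the disc of radius $1/M$ about $z$. By Jensen's formula, $G$ has $O(\log(S_z/|G(z)|))$ zeros in $\Delta_z$, and this is $O(L)$. By subharmonicity, $S_z^2$ is at most $CM^2$ times the integral of $|G|^2$ over the disc of radius $1.2/M$ about $z$. For a fixed scale these discs have bounded overlap. They lie in an annulus of area $O(1/M)$, on each circle of which the mean of $|G|^2$ is $O(M)$. Thus $\sum_zS_z^2\ll M^2$, and so $\sum_z\log^+(S_z/\sqrt M)\ll M$. Together with (i) and Definition \ref{good}, this shows that the discs of a scale $M\geq L^{12}$ contain $O(M)$ zeros. The smaller scales contribute $O(L^{13})$, and (ii) follows.

Let $\alpha$ be as in (iii). As $\alpha\neq0$, there is a scale $M\leq2K$ with $1/M\leq1-|\alpha|<2/M$. Choose $z\in\mathcal Z_M$ with $|\alpha-z|\leq0.6/M$. Let $\beta_1,\ldots,\beta_s$ be the zeros of $H$ in $\Delta_z$, so that $s\ll L$. Let $H_0$ be the quotient of $H$ by the Blaschke product of $\Delta_z$ with these zeros. Then $\log(Bn/|H_0|)$ is non-negative and harmonic in $\Delta_z$, and is $O(L)$ at $z$. Harnack's inequality gives $|H_0(\alpha)|\geq n^{-C}$. Hence
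\[n^{-C}\prod_{i=1}^s\frac{M|\alpha-\beta_i|}2\leq|H(\alpha)|\leq Bn|\alpha|^h.\]
If $c$ is small, the product is therefore at most $|\alpha|^{h/2}<1$. In particular $s\geq1$, and we may suppose that $h/(2s)\geq10K_0$. So some $\beta=\beta_i$ satisfies $M|\alpha-\beta|\leq2|\alpha|^{10K}$. Put $\tau=|\beta/\alpha-1|$. Since $|\alpha|^K\leq e^{-K/M}\leq M/K$ and $|\alpha|^K\leq e^{-1}$, we obtain $K\tau\leq2|\alpha|^{8K}\leq|\alpha|^K/10$. For $l\leq K$, it follows that
\[|\alpha^{-l}-\beta^{-l}|\leq|\alpha|^{-K}\big((1-\tau)^{-K}-1\big)\leq2K\tau|\alpha|^{-K}\leq1.\qedhere\]
\end{proof}

\subsection{Counting the possible factors}
We now fix $c$. Let $\mathcal A_k(H)$ be the set of monic irreducible $A\in\BZ[y]$ of degree $k$ such that $A^\sharp$ divides some continuation of $H$. It contains every monic irreducible factor of $T$ of degree $k$.

\begin{thm}\label{count}
Let $H$ be good, and let $k\geq2$.
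\begin{itemize}
\item[(i)] If $k\leq K_0$, then $|\mathcal A_k(H)|\leq\big(C(1+L^{13}/k)\big)^k$.
\item[(ii)] If $n^{2/3}\leq K\leq K_0$, then $\Phi_K$ takes at most $C^K$ values on $\mathcal A_k(H)$.
\end{itemize}
\end{thm}
\begin{proof}
Let $A\in\mathcal A_k(H)$, and let $G$ be a continuation divisible by $A^\sharp$. Write $A^\sharp=\prod(1-x/\alpha)$ and $s_l=\sum\alpha^{-l}\in\BZ$. The degree $k$ and the integers $s_1,\ldots,s_K$ determine $\Phi_K(A)$, and they determine $A$ if $K=k$. By Newton's identities, $s_1,\ldots,s_{l-1}$ determine $s_l$ modulo $l$. Call a root $\alpha$ \emph{deep} if $|\alpha|\leq1-1/K$. Proposition \ref{zeros} attaches to each deep root a zero $\beta$ of $H$, taken from a set of size $O(K+L^{13})$ which depends only on $H$ and $K$.

For (i), take $K=k$. There are at most $k$ deep roots, so there are at most $(C(1+L^{13}/k))^k$ possibilities for the multiset of the $\beta$. Every other root satisfies $|\alpha^{-l}|\leq4$ for $l\leq k$. Hence $s_l=\sum\beta^{-l}+O(k)$. Given the $\beta$, the number of vectors $(s_1,\ldots,s_k)$ is thus at most $\prod_{l\leq k}(Ck/l)\leq(Ce)^k$.

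For (ii), put $\alpha^*=\alpha^{-1}$ if $|\alpha|\geq1$, and $\alpha^*=\ov\alpha$ otherwise, and let
\[t_l=\sum_\alpha(\alpha^*)^l,\qquad w_l=\sum_{1-1/K<|\alpha|<1}\big(\alpha^{-l}-\ov\alpha^{\,l}\big).\]
There are $O(K)$ deep roots by Proposition \ref{zeros}, and so
\begin{equation}\label{split}
s_l=\sum\beta^{-l}+t_l+w_l+O(K)\qquad(1\leq l\leq K).
\end{equation}
We shall show that
\begin{equation}\label{small}
\sum_{l\leq K}\frac{|t_l|+|w_l|}l\ll K.
\end{equation}

For $t_l$ we use the usual energy estimate for algebraic numbers of small height (compare \cite{DK} and \cite{FRL}). Since $k\geq2$, the polynomial $A^\sharp$ is square-free, so its discriminant has modulus at least $1$. Its Mahler measure $\mathrm M$ is at most that of $G$, and hence at most $B(n+1)$. For any two roots we have
\[|\alpha_1^{-1}-\alpha_2^{-1}|\leq\max(1,|\alpha_1|^{-1})\max(1,|\alpha_2|^{-1})\,\big|1-\alpha_1^*\ov{\alpha_2^*}\big|.\]
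Put $\rho=1-1/n$, and note that $\sqrt\rho\,|1-u|\leq|1-\rho u|$ for $|u|\leq1$. Separating the diagonal terms, we find
\[\sum_{l\geq1}\frac{\rho^l|t_l|^2}l=-\sum_{\alpha_1,\alpha_2}\log\big|1-\rho\,\alpha_1^*\ov{\alpha_2^*}\big|\leq2kL+2k^2\log\frac1\rho+4k\log\mathrm M\ll nL.\]
By the Cauchy--Schwarz inequality, $\sum_{l\leq K}|t_l|/l\ll\sqrt n\,L\ll K$.

For $w_l$, let $\mathcal B(x)=\prod(\alpha-x)/(1-\ov\alpha x)$, the product being over the roots with $1-1/K<|\alpha|<1$. By the maximum principle, $|\mathcal B|\geq|G|/(B(n+1))$ in the unit disc. Take the scale $M$ with $K/4<M\leq K/2$. The function $-\log|\mathcal B|$ is non-negative and harmonic for $|x|<1-1/K$, and so in the disc of radius $1/M$ about each $z\in\mathcal Z_M$. It is $O(L)$ at these points, by Proposition \ref{zeros}(i). By Harnack's inequality, it is $O(L)$ on the whole circle $|x|=r_M$. On the other hand,
\[\log|\mathcal B(x)|=\log|\mathcal B(0)|-\mathrm{Re}\sum_{l\geq1}\frac{w_l}lx^l.\]
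Since $r_M^K\gg1$, Parseval's identity gives $\sum_{l\leq K}|w_l/l|^2\ll L^2$. Thus $\sum_{l\leq K}|w_l|/l\ll\sqrt K\,L$, and \eqref{small} is proved.

There are at most $C^K$ possibilities for the multiset of the $\beta$. By \eqref{small}, there are at most $C^K$ possibilities for the integers $e_l=\lceil(|t_l|+|w_l|)/l\rceil$, $l\leq K$. Given these data and $s_1,\ldots,s_{l-1}$, equation \eqref{split} leaves at most $C(K/l)(1+e_l)$ values for $s_l$. The product of these bounds is at most $(Ce)^K\exp(\sum e_l)$, and (ii) follows.
\end{proof}

\bigskip

\section{Irreducibility}
We now combine the two descriptions of the power sums.

\subsection{The factors of the trace polynomial}
\begin{thm}\label{trace}
With probability $1-O(n^{-\omega})$, the polynomial $T$ has no irreducible factor over $\BQ$ of degree $k$ with $3\omega\leq k\leq m/2$.
\end{thm}
\begin{proof}
By Propositions \ref{goodprob} and \ref{hensel}, it is enough to bound, conditionally on a good head $H$, the probability that $T$ has such a factor and satisfies the conclusion of Proposition \ref{hensel}.

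Suppose first that $k\leq m/L^2$. By Theorem \ref{count}(i) and Proposition \ref{fixed}, the probability of a factor of degree $k$ is at most
\[\Big(C(1+L^{13}/k)\sqrt{k/m}\Big)^k.\]
This is at most $n^{-k/3}$ if $k<L^{13}$, and at most $e^{-k}$ otherwise. The sum over $k\geq3\omega$ is $O(n^{-\omega})$.

Now let $m/L^2<k\leq m/2$, and put
\[K=\Big\lfloor\frac{ck\log(em/k)}L\Big\rfloor.\]
Then $m/L^3\ll K\leq K_0$, and $K=o(k)$. Let $J$ be an integer to be chosen, and let $N$ and $\kappa$ be given by Theorem \ref{anti}. If $A$ is a monic irreducible factor of degree $k$, write $AR_1=T_1R_2$ as in Proposition \ref{hensel}. Then
\begin{equation}\label{compare}
\Phi_K(T_1)=\Phi_K(A)+\Phi_K(R_1)-\Phi_K(R_2).
\end{equation}
The degree $k_1$ of $D_1$ differs from $k$ by at most $2m/L^5$, so that $K\leq k/2\leq k_1\leq11m/20$.

We count the possible data in \eqref{compare}. By Lemma \ref{divisors} and the choice of $K$, there are at most $C^K$ possibilities for $D_1$. By Theorem \ref{count}(ii), there are at most $C^K$ possibilities for $\Phi_K(A)$. The vector $\Phi_K(R_i)$ modulo $2^N\BZ_2^K$ is determined by $R_i$ modulo $2^{N+\lceil\log_2K\rceil}$. So the last two terms have $\exp(O_J(m/L^4))\leq2^K$ possibilities, once $n$ is large in terms of $J$.

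We conclude that $\Phi_K(T_1)\in\phi+2^N\BZ_2^K$ for some pair $(D_1,\phi)$ in a list which depends only on $H$, $k$ and $J$. The list has at most $C_2^K$ members, where $C_2$ is independent of $J$. By Theorem \ref{anti}, the probability of this event is at most
\[C_2^K\big(2^{-JK}+2^{-\kappa k/2}\big).\]
Choose $J$ with $2^J\geq4C_2$. Since $K=o(k)$, the bound is then at most $2^{-K}$ for large $n$. The sum over $k$ is again $O(n^{-\omega})$.
\end{proof}

\subsection{The factors of $P$}
\begin{thm}[Theorems \ref{main1} and \ref{main2}]\label{main2'}
With probability $1-O(n^{-\omega})$, we have $T=ZA$, where $A^\sharp$ is irreducible and $Z^\sharp$ is a product of cyclotomic polynomials of total degree $O(1)$. Moreover, $Z=1$ with probability $1-O(n^{-1/2})$.
\end{thm}
\begin{proof}
The roots of $P$ have modulus at most $B+1$. So the monic irreducible factors of $T$ of degree less than $3\omega$ belong to a fixed finite set $\mathcal L$. By Proposition \ref{fixed}, with probability $1-O(n^{-\omega})$ none of them divides $T$ to the power $2\omega$. By Theorem \ref{trace}, we may therefore assume that $T=ZA$, where $A$ is irreducible and $Z$ is a product of $O(1)$ members of $\mathcal L$. Proposition \ref{fixed} also shows that $Z\neq1$ has probability $O(n^{-1/2})$.

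Suppose that $Q\in\mathcal L$ and that $Q^\sharp$ is not a product of cyclotomic polynomials. By Kronecker's theorem, $Q$ has a root $\eta=\alpha+\alpha^{-1}$ with $|\alpha|>1$, and $|u_i(\eta)|\asymp|\alpha|^i$ for large $i$. Choose $\gg m$ indices in $[1,m-1]$ along which $|u_i(\eta)|$ is non-zero and increases by a factor of at least $8B$ at each step. When the other coefficients are fixed, at most one choice of the coefficients at these indices gives $T(\eta)=0$. So $Q$ divides $T$ with exponentially small probability.

It remains to consider $A^\sharp$. If $A$ has a root $\eta\in(-2,2)$, then $x^2-\eta x+1$ is irreducible over the real field $\BQ(\eta)$, and so $A^\sharp$ is irreducible. Suppose that $A$ has no such root. Let $e\in\{0,1\}$ be the parity of $n$. Then
\[(x+1)^eZ^\sharp(x)P(x)=x^d(y+2)^eZ(y)^2A(y)\]
for some $d$, and $(y+2)^eZ^2A$ does not change sign on $[-2,2]$. Hence the $L^1$-norm of the left side on the unit circle is the modulus of its coefficient of $x^d$, which is $O(1)$. By the theorem of McGehee, Pigno and Smith \cite{MPS}, an integer polynomial with $s$ non-zero terms has $L^1$-norm $\gg\log s$. So the left side has $O(1)$ non-zero coefficients, all of them bounded. This leaves $n^{O(1)}$ possibilities for $P$, each of probability at most $(1-\delta)^{m-1}$, and the proof is complete.
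\end{proof}

\bigskip

\section{Applications}
We end with two applications to polynomials with random signs.

\subsection{Reducible reciprocal Littlewood polynomials}
\begin{proof}[Proof of Theorem \ref{main3}]
Changing the sign of $P$ if necessary, we may assume that it is monic. Take $\omega=1$ in Theorem \ref{main2'}. By Proposition \ref{fixed}, the members of $\mathcal L$ of degree $2$ contribute $O(1/n)$ to the probability that $P$ is reducible, and so do pairs of linear factors. Up to $O(1/n)$, this probability is therefore the sum of the $\BP(T(\eta)=0)$ over $\eta\in\{0,\pm1,\pm2\}$.

If $\eta$ is even, then so are all the $Y_i(\eta)$, and $T(\eta)$ is odd. Let $\eta=\pm1$. Then $|Y_i(\eta)|$ is $2$ if $3\mid i$, and is $1$ otherwise. So $T(\eta)\equiv1+m-\lfloor m/3\rfloor\bmod2$, and $T(\eta)$ is even precisely when $n\equiv2\bmod6$. In that case, $T(\eta)$ is a bounded constant plus a sum of independent symmetric variables, of which $2m/3+O(1)$ are $\pm1$ and the rest are $\pm2$. Its variance is $n+O(1)$, and its span is $2$. The local central limit theorem gives
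\[\BP(T(\eta)=0)=\frac2{\sqrt{2\pi n}}+O\Big(\frac1n\Big).\]
Adding the two values of $\eta$ gives the result.
\end{proof}

\subsection{Random cosine polynomials}
\begin{thm}
Let $\epsilon_1,\ldots,\epsilon_m$ be independent uniform signs, and put $f(\theta)=\sum_{k=1}^m\epsilon_k\cos k\theta$. With probability $1-O(m^{-1/2})$, all the complex zeros $\theta$ of $f$ are simple, and the numbers $e^{\sqrt{-1}\,\theta}$ form a single Galois orbit of algebraic units of degree $2m$.
\end{thm}
\begin{proof}
Put $x=e^{\sqrt{-1}\,\theta}$. Then $2\epsilon_mx^mf(\theta)$ is the monic reciprocal polynomial of degree $2m$ with $a_m=0$ and $a_{m-k}=\epsilon_m\epsilon_k$. Condition $(\mathrm{Bal})$ does not involve $a_m$, and so Theorem \ref{main1} applies.
\end{proof}

\begin{thebibliography}{BHKP23}

\bibitem[BHKP23]{BHKP} L.~Bary-Soroker, D.~Hokken, G.~Kozma and B.~Poonen, \emph{Irreducibility of Littlewood polynomials of special degrees}, arXiv preprint (2023).

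\bibitem[BKK23]{BKK} L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma, \emph{Irreducibility of random polynomials: general measures}, Invent. Math. \textbf{233} (2023), 1041--1120.

\bibitem[BK20]{BK} L.~Bary-Soroker and G.~Kozma, \emph{Irreducible polynomials of bounded height}, Duke Math. J. \textbf{169} (2020), 579--598.

\bibitem[BLM13]{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration inequalities: a nonasymptotic theory of independence}, Oxford University Press, 2013.

\bibitem[BV19]{BV} E.~Breuillard and P.~P.~Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. \textbf{223} (2019), 195--249.

\bibitem[DK98]{DK} A.~Dubickas and S.~V.~Konyagin, \emph{On the number of polynomials of bounded measure}, Acta Arith. \textbf{86} (1998), 325--342.

\bibitem[FRL06]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

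\bibitem[FJZ22]{FJZ} A.~Ferber, V.~Jain and Y.~Zhao, \emph{On the number of Hadamard matrices via anti-concentration}, Combin. Probab. Comput. \textbf{31} (2022), 455--477.

\bibitem[Fil99]{Fil} M.~Filaseta, \emph{On the factorization of polynomials with small Euclidean norm}, Number theory in progress, Vol.~1, de Gruyter, 1999, 143--163.

\bibitem[GW11]{GW} W.~T.~Gowers and J.~Wolf, \emph{Linear forms and higher-degree uniformity for functions on $\BF_p^n$}, Geom. Funct. Anal. \textbf{21} (2011), 36--69.

\bibitem[Hal77]{Hal} G.~Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. \textbf{8} (1977), 197--211.

\bibitem[vH02]{vH} M.~van Hoeij, \emph{Factoring polynomials and the knapsack problem}, J. Number Theory \textbf{95} (2002), 167--189.

\bibitem[HK25]{HK} D.~Hokken and D.~Koukoulopoulos, \emph{Irreducibility and Galois groups of random reciprocal polynomials of large degree}, arXiv preprint (2025).

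\bibitem[Kon99]{Kon} S.~V.~Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. \textbf{88} (1999), 333--350.

\bibitem[Lov19]{Lov} S.~Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No.~7.

\bibitem[MPS81]{MPS} O.~C.~McGehee, L.~Pigno and B.~Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. \textbf{113} (1981), 613--618.

\bibitem[Odl88]{Odl} A.~M.~Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

\bibitem[OP93]{OP} A.~M.~Odlyzko and B.~Poonen, \emph{Zeros of polynomials with $0,1$ coefficients}, Enseign. Math. \textbf{39} (1993), 317--348.

\bibitem[Rog61]{Rog} B.~A.~Rogozin, \emph{An estimate for concentration functions}, Theory Probab. Appl. \textbf{6} (1961), 94--97.

\end{thebibliography}

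\end{document}
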